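\documentclass[11pt,leqno]{article}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HK}{\operatorname{HK}}
\newcommand{\SE}{\operatorname{SE}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\tsp}{\textsf{TSP}}
\newcommand{\mtsp}{\textsf{Metric-TSP}}
\newcommand{\atsp}{\textsf{Asymmetric-TSP}}

\title{Computing the Held-Karp Bound is Equivalent to\\
Linear Programming in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that computing the Held-Karp bound exactly is equivalent to general
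linear programming under nearly linear time reductions. In one direction, given
an edge-weighted graph with $m$ edges and $n$ vertices, we sample a linear
program with $O(m\log^3 n)$ nonzeros whose optimum value equals the Held-Karp
bound with high probability. The classical flow formulation has size
$\Theta(mn)$. In the other direction, we turn any linear system of bit size $N$
into an unweighted graph of maximum degree $3$ on $n=O(N)$ vertices whose
Held-Karp bound is $n$ if and only if the system is feasible. Both reductions
recover solutions and tolerate numerical error.

We also compute a $(1+\eps)$-approximate solution to the Held-Karp LP in
$\min\{m^{2.372},\,n^{2.5+o(1)}\}\cdot\polylog(1/\eps)$ time, for both \mtsp{}
and \atsp. To our knowledge these are the first subcubic algorithms with
polylogarithmic dependence on $1/\eps$.
\end{abstract}

\section{Introduction}

Most of what is known about the \emph{Traveling Salesman Problem} (\tsp) passes
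through one linear program, the Subtour Elimination LP of Dantzig, Fulkerson and
Johnson~\cite{DFJ}. Its optimum value is called the \emph{Held-Karp
bound}~\cite{HK}. Exact solvers start from this LP~\cite{ABCC}, and so do the
best approximation algorithms~\cite{TV}. This paper is about the complexity of
solving it.

An instance of \mtsp{} is a connected graph $G=(V,E)$ with $n\ge3$ vertices,
$m\le n^2$ edges and positive edge costs $c$; the goal is a cheapest closed walk
through all vertices. For $S\subseteq V$, let $\delta(S)$ be the set of edges
with exactly one end in $S$, and let $E[S]$ be the set with both ends in $S$. We
write $y(F)=\sum_{e\in F}y_e$, and define
\begin{align*}
Q(G)&=\{y\in\R^E_{\ge0} : y(\delta(S))\ge2
        \text{ for all }\emptyset\ne S\subsetneq V\},\\
\SE(G)&=\{y\in Q(G) : y(\delta(v))=2\text{ for all }v\in V\}.
\end{align*}
The second set is the \emph{subtour polytope} of $G$. The Held-Karp bound is the
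minimum cost of a point in the subtour polytope of the metric completion of
$(G,c)$. By a theorem of Cunningham (see~\cite{MMP}) and Goemans and
Bertsimas~\cite{GB}, it can be computed on $G$ itself:
\begin{equation}\label{eq:hk}
\HK(G,c)=\min\{\ip{c}{y} : y\in Q(G)\}.
\end{equation}
In \atsp{} the graph is directed and strongly connected. We then define
$\delta(S)$ and $Q(G)$ in the underlying undirected multigraph, and require
in~\eqref{eq:hk} that $y$ also be a circulation. A circulation lies in $Q(G)$
exactly when at least one unit leaves each nonempty $S\subsetneq V$, so this is
the usual asymmetric bound (see~\cite{TV}). In both cases we
call~\eqref{eq:hk} the \emph{Held-Karp LP}.

\paragraph{On the complexity of the Held-Karp LP.}
Chekuri and Quanrud~\cite{CQ}, improving on Plotkin, Shmoys and
Tardos~\cite{PST} and on Garg and Khandekar~\cite{Kh}, computed a
$(1+\eps)$-approximate solution for undirected graphs in $O(m\log^4n/\eps^2)$
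time. This is essentially optimal for constant $\eps$. They framed their work
by broader questions that go back to~\cite{BP,GB}: what is the time needed to
compute the bound, and can it be done by a strongly polynomial or a
combinatorial algorithm?

Much less is known at high accuracy. The cut constraints can be replaced by
$n-1$ flows, which gives an explicit LP of size $\Theta(mn)$ (see~\cite{Y}).
Tardos's theorem~\cite{Ta} solves that LP in strongly polynomial time, but it
calls a general LP algorithm. The best high-accuracy bound we know of is
$O(n^3\log(n/\eps))$, even for sparse graphs. It comes from running the cutting
plane method of~\cite{JLSW} on the $n$-variable Lagrangian dual of Held and
Karp. Two possibilities were therefore open. The exponentially many constraints
might make the problem harder than an explicit LP with $m$ nonzeros. Or the
graph structure might make it easier, as is believed of network flow.

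\paragraph{The main results.}
We rule out both. The \emph{size} of an integer system $Ax=b$, $x\ge0$ is its
number of rows and columns plus $\sum_a\lceil\log_2(|a|+1)\rceil$, where $a$
ranges over the entries of $A$ and $b$. Systems are given by lists of nonzero
entries. The notation $\tO$ hides polylogarithmic factors, and ``with high
probability'' means with probability $1-O(n^{-\gamma})$ for any chosen constant
$\gamma$.

\begin{theorem}\label{thm:main}
\textup{(a)} Given an undirected or directed instance $(G,c)$, one can sample in
$O(m\log^3n)$ time a linear program with objective $\ip{c}{y}$, right-hand sides
in $\{0,2\}$, and a $\{0,\pm1\}$ constraint matrix with $O(m\log^3n)$ rows,
columns and nonzeros. Its optimum value is at most $\HK(G,c)$, and is equal to
$\HK(G,c)$ with high probability. Moreover, for a suitable $h=O(\log n)$, if $h$
such programs are sampled and solved independently, then with high probability
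the average of the $h$ vectors $y$ is an optimal solution to the Held-Karp LP.

\textup{(b)} Given an integer system $Ax=b$, $x\ge0$ of size $N$, one can
construct deterministically in $\tO(N)$ time a connected simple graph $G$ of
maximum degree $3$ on $n=O(N)$ vertices such that the system is feasible if and
only if $\HK(G,\ones)=n$. In that case every optimal solution to the Held-Karp
LP gives a solution $x$, by selecting coordinates and multiplying by a power of
two.
\end{theorem}

So for every $a\ge1$, one can decide whether $\HK(G,c)$ is at most a given number
in randomized $\tO(N^a)$ time, where $N$ is the bit length of the input, if and
only if one can decide LP feasibility within the same bound. Optimization
reduces to feasibility by combining the primal and the dual. The word
``combinatorial'' has no formal definition, but part (b) shows what the old
question asks for: such an algorithm, even for unit costs and degree $3$, would
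solve every linear program after a gadget substitution of linear size.

Our second result is a pair of faster algorithms. As in the LP solvers they
call, time here counts arithmetic operations on real numbers.

\begin{theorem}\label{thm:algo}
Given an undirected or directed instance $(G,c)$ and $\eps\in(0,1/2)$, a feasible
solution to the Held-Karp LP of cost at most $(1+\eps)\HK(G,c)$ can be computed
with high probability
\begin{itemize}
\item[\textup{(a)}] in $O(m^{2.372}\log(n/\eps))$ time, and
\item[\textup{(b)}] in $n^{2.5+o(1)}\polylog(1/\eps)$ time.
\end{itemize}
\end{theorem}

The exponent in (a) is that of the general LP solver of Cohen, Lee and
Song~\cite{CLS}, and any improvement to it carries over. For example, the
recently announced bound $\omega\le9/4$ on the matrix multiplication
exponent~\cite{OAI} lowers it to $2.344$. Part (b) covers explicitly given
metrics, where $m=\Theta(n^2)$.

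Theorem~\ref{thm:main}(b) is a special case of the following universality
theorem.

\begin{theorem}\label{thm:univ}
Let $P=\{x\in\R^d: Ax=b,\ x\ge0\}$ be given by an integer system of size $N$. Let
$M$ be one plus the largest $\ell_1$-norm of a row of $[A\mid b]$, and let
$U\ge1$ be an integer. In $\tO(N+\log U)$ time one can construct a connected
simple graph $G$ of maximum degree $3$ on $n=O(N+\log U)$ vertices, edges
$e_1,\dots,e_d$, and a power of two $\Gamma$, such that the map
$\pi(y)=\Gamma\cdot(y_{e_1},\dots,y_{e_d})$ has the following properties.
\begin{itemize}
\item[\textup{(i)}] $\pi$ is injective on $\SE(G)$, and
$P\cap[0,U]^d\subseteq\pi(\SE(G))\subseteq P$.
\item[\textup{(ii)}] If $y\in Q(G)$ and $y(E)\le(1+\eps)n$, then
$\|A\pi(y)-b\|_\infty=O(\eps n^2M^2U)$.
\end{itemize}
\end{theorem}

The polytope $\SE(G)$ is a face of $\SE(K_n)$. By (i), every rational polytope is
therefore affinely isomorphic to a face of a subtour polytope. By (ii), an
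algorithm that finds $(1+\eps)$-approximate solutions to the Held-Karp LP in
$m^a\polylog(n/\eps)$ time would solve any system with a solution in $[0,U]^d$,
to additive error $\beta$, in $N^a\polylog(NMU/\beta)$ time. In particular, the
factor $1/\eps^2$ in~\cite{CQ} cannot be replaced by $\polylog(1/\eps)$ unless
all polynomially bounded linear programs can be solved to high accuracy in
nearly linear time.

\subsection{Design of the reductions}

The flow formulation is large because it implies all cut constraints. To preserve
the optimum of one objective it is enough to imply the constraints that are tight
at one optimal solution, and there are only polynomially many of these. We do not
know which they are. We therefore build a random system that accepts every point
of $Q(G)$ and implies each fixed cut constraint with high probability. For a set
$R$ of terminals, one multiflow certifies all cuts that contain exactly one
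terminal, and this multiflow can be written with $\lceil\log_2 n\rceil$
commodities. Then $O(\log^2n)$ random sets $R$ suffice. An optimal solution of
the random LP need not lie in $Q(G)$. We show that an average of $O(\log n)$
independent solutions does, with no loss in any constraint.

On dense graphs this LP has too many rows. There we use a different system, with
$\tO(n)$ rows, that implies the constraint of every set that is connected in a
given tree. A few trees from a packing handle all nearly tight cuts of the
current solution. We can then move a fixed fraction of the way towards the
optimum of the relaxed problem, which gives geometric convergence.

For the converse we start with a graph whose subtour polytope is a product of
triangles. We tie coordinates together with the exclusive-or gadget from the
NP-hardness proof for Hamiltonian cycles in~\cite{GJT}. Two subtour constraints
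inside this gadget force the equation $y_e+y_f=1$ even for fractional solutions.

\subsection{Related Work}

The approximation scheme of~\cite{CQ} has been extended to the LP for
$k$-edge-connected subgraphs by Chalermsook et al.~\cite{CHNSSY}, and made
parallel by Koh, Weinstein and Yingchareonthawornchai~\cite{KWY}. These algorithms
use multiplicative weights and depend polynomially on $1/\eps$.

Compact formulations of minimum cut are studied in~\cite{Y,CKLNP}; they have cubic
size on complete graphs. For the related spanning tree polytope, a recent preprint
proves a near-cubic lower bound~\cite{XC}. Our random system is not an extended
formulation in this sense. Its projection may be larger than $Q(G)$, and it is
exact only for an objective chosen independently of the sample. Sampling terminals
at $O(\log n)$ rates and separating them by binary labels are ideas from the
isolating cuts method of Li and Panigrahi~\cite{LP} and Abboud, Krauthgamer and
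Trabelsi~\cite{AKT}. That method computes cuts for known capacities, and its last
step depends on the outcome of the earlier ones. Our capacities are variables, and
we replace that step by the multiflow theorem of Lov\'asz~\cite{Lo} and
Cherkassky~\cite{Ch}.

Our algorithm for dense graphs, like~\cite{CQ}, takes from Karger~\cite{K00} the
idea of capturing near-minimum cuts by a few trees of a packing. The system we
attach to a tree is a fractional relative of Brualdi's basis exchange
theorem~\cite{Br}. The damped update resembles in-out separation~\cite{BN}.

Several other problems are known to be as hard as linear programming. They include
two-commodity flow (Itai~\cite{It}; in nearly linear time by Ding, Kyng and
Zhang~\cite{DKZ}), three-way transportation (De Loera and Onn~\cite{DO}), and the
relaxations of set cover and other NP-hard problems (Pr\r{u}\v{s}a and
Werner~\cite{PW}). The arithmetic in Section~\ref{sec:triples} follows this line
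of work. Those problems are explicit LPs, so the reverse reduction is not an issue
for them. For \tsp, Billera and Sarangarajan~\cite{BS} realized all $0/1$
polytopes as faces of the integral asymmetric \tsp{} polytope, and Boyd and
Pulleyblank~\cite{BP} showed that vertices of the subtour polytope can have
complicated fractional structure.

\paragraph{Organization.}
Section~\ref{sec:isolate} constructs the random LP and analyzes averaging.
Section~\ref{sec:trees} develops the relaxation for dense graphs.
Section~\ref{sec:encode} encodes linear systems in graphs and can be read on its
own. Section~\ref{sec:final} proves the three theorems. Numerical details of
calling the LP solvers are in the appendix.

\section{Isolating cuts and a sparse relaxation}\label{sec:isolate}

We use the following bound of Karger and Stein~\cite{KS} throughout.

\begin{theorem}[\cite{KS}]\label{thm:count}
A weighted graph with minimum cut value $\lambda>0$ has $O(n^4)$ cuts of weight at
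most $2\lambda$.
\end{theorem}

A \emph{relaxation} is a system of linear equations and inequalities in
nonnegative variables, with coefficients and right-hand sides in $[-2,2]$, with
two properties. First, each $y_e$ is a variable or stands for a sum of variables,
and different edges use different variables. Second, every $y\in Q(G)$ arises from
a solution in which no variable exceeds $y(E)$. The \emph{size} of a relaxation is
its total number of variables, constraints and nonzeros.

A relaxation \emph{enforces} the cut $\delta(S)$ if the following holds for every
$\beta\ge0$: any nonnegative vector whose constraint violations sum to at most
$\beta$ has $y(\delta(S))\ge2-2\beta$. For exact computation only the case
$\beta=0$ matters.

\paragraph{One set of terminals.}
Let $R\subseteq V$ with $|R|\ge2$. An \emph{$R$-path} is a path whose ends are
distinct vertices of $R$.

\begin{theorem}[{\cite{Lo,Ch}; see \cite[Chapter 73]{Sch}}]\label{thm:lc}
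For any capacities $y\in\R^E_{\ge0}$ there is a fractional packing of $R$-paths
into $y$ such that, for every $t\in R$, the paths with an end at $t$ have total
weight $\min\{y(\delta(S)):S\cap R=\{t\}\}$.
\end{theorem}

Let $\ell=\lceil\log_2n\rceil$, and give the vertices distinct labels
$\sigma(v)\in\{\pm1\}^\ell$. For each $i\le\ell$, each edge $e$ and each end $u$
of $e$, we have a variable $f_i(e,u)\ge0$ for the flow of commodity $i$ that
leaves $u$ along $e$. The net flow out of $u$ is
$\partial f_i(u)=\sum_{e=uv}(f_i(e,u)-f_i(e,v))$. The system $\mathcal F(R)$ is
\begin{align}
\textstyle\sum_{i}\bigl(f_i(e,u)+f_i(e,v)\bigr)&\le y_e
  &&\text{for all }e=uv\in E,\label{eq:f1}\\
\partial f_i(v)&=0
  &&\text{for all }v\notin R\text{ and }i\le\ell,\label{eq:f2}\\
\textstyle\sum_{i}\sigma_i(t)\,\partial f_i(t)&\ge2
  &&\text{for all }t\in R.\label{eq:f3}
\end{align}

\begin{lemma}\label{lem:one}
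$\mathcal F(R)$ is a relaxation of size $O(m\log n)$. It enforces $\delta(S)$
whenever $|S\cap R|=1$.
\end{lemma}

\begin{proof}
Each flow variable appears in three constraints, which gives the size.

Let $y\in Q(G)$ and take the packing of Theorem~\ref{thm:lc}. Every terminal is an
end of paths of total weight at least $2$. For each path, choose a coordinate $i$
in which the labels of its ends differ. Send the weight of the path along it as
commodity $i$, from the end with $\sigma_i=+1$ to the end with $\sigma_i=-1$. Then
\eqref{eq:f1} and \eqref{eq:f2} hold. A path contributes its weight to the left
side of \eqref{eq:f3} at both of its ends, and contributes zero at all other
terminals. So \eqref{eq:f3} holds too.

Now let $S\cap R=\{t\}$. Using \eqref{eq:f1}, \eqref{eq:f2} and \eqref{eq:f3} in
turn, every solution satisfies
\[
y(\delta(S))\ \ge\ \sum_i\sigma_i(t)\sum_{v\in S}\partial f_i(v)
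\ =\ \sum_i\sigma_i(t)\,\partial f_i(t)\ \ge\ 2.
\]
Each constraint is used at most once, with multiplier $\pm1$. Hence violations
that sum to $\beta$ weaken the conclusion by at most $\beta$.
\end{proof}

\paragraph{Sampling the terminals.}
Fix a large constant $\gamma$. For each $j=1,\dots,\ell$, draw
$\lceil30\gamma\ln n\rceil$ independent sets $R$, each containing every vertex
independently with probability $2^{-j}$. Discard the sets with fewer than two
vertices. Let $\mathcal F$ be the union of the systems $\mathcal F(R)$. They share
the variables $y$ and have separate flow variables.

\begin{lemma}\label{lem:sample}
$\mathcal F$ is a relaxation of size $O(m\log^3n)$, and it can be written down in
$O(m\log^3 n)$ time. It enforces each fixed cut with probability at least
$1-n^{-\gamma}$.
\end{lemma}

\begin{proof}
Only the last claim needs proof. Let $S$ be the smaller side of the cut, let
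$s=|S|\le n/2$, and let $j=\lceil\log_2(2s)\rceil\le\ell$. For $p=2^{-j}$ we have
$1/4<sp\le1/2$. A set $R$ drawn at rate $p$ contains exactly one vertex of $S$
with probability
\[
sp(1-p)^{s-1}\ge sp(1-sp)\ge3/16.
\]
Since $|V\setminus S|\ge s$, it independently meets $V\setminus S$ with
probability at least $3/16$. Both events occur with probability more than $1/30$,
and then Lemma~\ref{lem:one} applies. All draws at this rate fail with probability
at most $n^{-\gamma}$.
\end{proof}

\paragraph{The optimum value.}
Let $\widehat Q\supseteq Q(G)$ be the set of vectors $y$ that extend to a solution
of $\mathcal F$.

\begin{lemma}\label{lem:value}
Fix $c\in\R^E$ and a convex set $K\subseteq\R^E$ such that $\ip{c}{y}$ attains a
minimum over $Q(G)\cap K$. With probability $1-O(n^{4-\gamma})$, its minimum over
$\widehat Q\cap K$ is the same.
\end{lemma}

\begin{proof}
Fix a minimizer $y^*\in Q(G)\cap K$ before sampling. The cuts with
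$y^*(\delta(S))=2$ are minimum cuts for $y^*$. By Theorem~\ref{thm:count} and
Lemma~\ref{lem:sample}, $\mathcal F$ enforces all of them with the stated
probability. Assume it does, and let $y\in\widehat Q\cap K$. For small $\theta>0$
consider the point $(1-\theta)y^*+\theta y\in K$. It satisfies the cut constraints
that are tight at $y^*$, because $y$ does. It satisfies the others by continuity.
So it costs no less than $y^*$, and $\ip{c}{y}\ge\ip{c}{y^*}$.
\end{proof}

\paragraph{Obtaining a feasible solution.}
The next lemma turns vectors that satisfy each cut with high probability into one
vector that satisfies all cuts.

\begin{lemma}\label{lem:avg}
Let $a=\lceil\log_2(2m)\rceil$ and $h=2a+1$. Let $y_1,\dots,y_h\in\R^E_{\ge0}$ be
independent random vectors with $\Pr[y_i(\delta(S))<2]\le\rho$ for every $i$ and
every cut $\delta(S)$. Then their average lies in $Q(G)$ with probability
$1-O(h^2n^4\rho)$.
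\end{lemma}

\begin{proof}
Let $w_0$ be the vector with value $1/m$ on every edge. Fix $i$, and list the $h$
vectors in a fixed order with $y_i$ last. For $0\le j<h$, let $w_j$ be $w_0$ plus
the sum of the first $j$ vectors, and let $\lambda_j$ be the minimum cut value for
$w_j$. Since $G$ is connected, $\lambda_0\ge1/m$.

Call step $j$ \emph{good} if the $(j+1)$st vector gives weight at least $2$ to
every cut whose $w_j$-weight is at most $2\lambda_j$. There are $O(n^4)$ such
cuts, and the $(j+1)$st vector is independent of $w_j$. So a step is good with
probability $1-O(n^4\rho)$. By a union bound we may assume that all steps are good
for all choices of $i$.

For $j<h-1$, a good step gives $\lambda_{j+1}\ge\min\{2\lambda_j,\lambda_j+2\}$.
Hence $\lambda_a\ge2$, and then $\lambda_{h-1}=\lambda_{2a}\ge2+2a=h+1$. The last
step is also good, so $y_i$ gives weight at least $2$ to every cut whose
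$w_{h-1}$-weight is at most $2h+2$.

Suppose some cut has $\sum_jy_j(\delta(S))<2h$. For each choice of $i$ we get
$w_{h-1}(\delta(S))<2h+1$, and therefore $y_i(\delta(S))\ge2$. Summing over $i$
gives a contradiction.
\end{proof}

\begin{remark}
The set $K$ in Lemma~\ref{lem:value} is arbitrary, and averaging preserves
membership in $K$. So a global edge-connectivity requirement can be added to any
linear program at a cost of $O(m\log^3n)$ nonzeros, provided the resulting program
has an optimum. Examples are the LPs for $k$-edge-connected spanning subgraphs,
with or without degree bounds, and for $s$-$t$ path \tsp. For the latter, join a
new vertex to $s$ and $t$ by edges whose values are fixed to $1$.
\end{remark}

\section{Tree packings and dense graphs}\label{sec:trees}

The system $\mathcal F$ has rows for each edge. In this section we build a
relaxation with only $\tO(n)$ rows that enforces all nearly tight cuts of a given
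point $x\in Q(G)$. Fix a root $r\in V$. Every cut can be written as $\delta(S)$
with $\emptyset\ne S\subseteq V-r$.

\subsection{Constraints induced by a tree}

Let $T$ be a tree on the vertex set $V-r$; it need not be a subgraph of $G$. Call
the vertices and edges of $T$ \emph{resources}. Given $y$, each edge of $T$ has
capacity $1$, and each vertex $v$ has capacity $y(\delta(v))/2-1$. If $T[S]$ is
connected, its resources have total capacity
\begin{equation}\label{eq:cap}
(|S|-1)+\sum_{v\in S}\Bigl(\frac{y(\delta(v))}2-1\Bigr)
= y(E[S])+\frac{y(\delta(S))}2-1.
\end{equation}
Thus $y(\delta(S))\ge2$ says that these resources can absorb the weight $y(E[S])$.
We will require that the weight of each edge $uv$ of $G-r$ be distributed among
the resources on the $u$-$v$ path of $T$, within the capacities.

\paragraph{A small network.}
Take a centroid decomposition of $T$: choose a vertex whose removal leaves
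components of at most half the size, and recurse on the components. For each
centroid $z$, and each vertex $v$ of the component in which $z$ was chosen, let
$P(v,z)$ be the path of $T$ from $v$ to $z$. There are $O(n\log n)$ such paths.

The network has a node for each of these paths and a sink for each resource. The
node $P(v,z)$ has an arc to the sink $v$. If $v\ne z$ and $v'$ follows $v$ on the
path, it also has arcs to the sink $vv'$ and to the node $P(v',z)$. The network is
acyclic, and the sinks reachable from a node are exactly the resources on its path.

For an edge $e=uv$ of $G-r$, let $z$ be the first centroid chosen on the $u$-$v$
path of $T$. That path is $P(u,z)\cup P(v,z)$. The system $\mathcal H(T)$ splits
$y_e$ into two nonnegative parts and injects them at the nodes $P(u,z)$ and
$P(v,z)$. It has a flow variable for each arc, a conservation equation at each path
node, and a capacity constraint at each sink.

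\begin{lemma}\label{lem:hall}
Every $y\in Q(G)$ extends to a solution of $\mathcal H(T)$. The system enforces
$\delta(S)$ for every nonempty $S\subseteq V-r$ with $T[S]$ connected.
\end{lemma}

\begin{proof}
Let $y\in Q(G)$. Then all capacities are nonnegative. By the max-flow min-cut
theorem, it suffices to show that for every set $X$ of edges of $G-r$, the
resources on the tree paths of these edges have capacity at least $y(X)$. The union
of those paths consists of vertex-disjoint subtrees $T[S_1],\dots,T[S_j]$, and
$X\subseteq\bigcup_iE[S_i]$. By \eqref{eq:cap}, their capacity is at least
$\sum_iy(E[S_i])\ge y(X)$.

Now let $T[S]$ be connected. Consider the path nodes and resources contained in
$T[S]$. No arc leaves this part of the network, and at least $y(E[S])$ is injected
into it. Add up its constraints. If the violations sum to at most $\beta$, then
\eqref{eq:cap} gives $y(E[S])\le y(E[S])+y(\delta(S))/2-1+\beta$, that is,
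$y(\delta(S))\ge2-2\beta$.
\end{proof}

\paragraph{Several trees.}
Suppose we have trees $T_1,\dots,T_k$. Equations stating that all $k$ splits of
$y_e$ have the same sum would again cost rows for each edge. We use more columns
instead. For each edge $e$ and each $s\in\{0,1\}^k$, take a variable
$y_{e,s}\ge0$, and let $y_e$ stand for $\sum_sy_{e,s}$. In $\mathcal H(T_i)$, the
two parts of $y_e$ are $\sum_{s:s_i=0}y_{e,s}$ and $\sum_{s:s_i=1}y_{e,s}$. Any $k$
splits of $y_e$ arise in this way, from a product distribution on $\{0,1\}^k$. Each
new variable appears in $O(k)$ constraints. Lemma~\ref{lem:hall} now gives the
following.

\begin{lemma}\label{lem:many}
Given trees $T_1,\dots,T_k$ on $V-r$, one can construct in $\tO(k2^km)$ time a
relaxation of size $\tO(k2^km)$, with $O(kn\log n)$ constraints, that enforces
$\delta(S)$ whenever some $T_i[S]$ is connected.
\end{lemma}

\subsection{Covering the nearly tight cuts}

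We need $k=o(\log n)$, so each tree must miss a given cut with probability $o(1)$.
Set $\eta=2^{-\lceil\sqrt{\log_2n}\,\rceil}/16=n^{-o(1)}$.

\begin{lemma}\label{lem:cover}
Given $x\in Q(G)$, one can sample in $n^{2+o(1)}$ time $k=O(\sqrt{\log n})$ trees
on $V-r$ such that, with high probability, every nonempty $S\subseteq V-r$ with
$x(\delta(S))\le2(1+\eta)$ is connected in one of them.
\end{lemma}

\begin{proof}
Call these sets $S$ \emph{nearly tight}. By Theorem~\ref{thm:count} there are
$O(n^4)$ of them.

We use Karger's sampling theorem~\cite{K99}: if the edges of an unweighted
multigraph are kept independently, and every cut has expected size at least
$C\eta^{-2}\log n$ for a large enough constant $C$, then with high probability
every cut is within a factor $1\pm\eta$ of its expected size. Let
$\lambda=\lceil C\eta^{-2}\log n\rceil$. Make $2\lambda$ copies of each edge $e$,
and keep each copy with probability $\min\{x_e,3\}/4$. In the resulting multigraph
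$H$, every cut has expected size at least $\lambda$, and every nearly tight cut has
expected size at most $(1+\eta)\lambda$. Let $\kappa=\lceil(1-\eta)\lambda\rceil$.
With high probability $H$ is $\kappa$-edge-connected, and every nearly tight cut
has at most $(1+\eta)^2\lambda\le(1+4\eta)\kappa$ edges of $H$.

Replace each edge of $H$ by two opposite arcs. By Edmonds's theorem~\cite{Ed}, this
digraph contains $\kappa$ arc-disjoint spanning arborescences directed away from
$r$. Gabow's algorithm~\cite{Ga} finds them in $n^2\kappa^{O(1)}=n^{2+o(1)}$ time.

Let $S$ be nearly tight. Every arborescence enters $S$, and at most
$(1+4\eta)\kappa$ arcs enter $S$ in all. So at most $4\eta\kappa$ arborescences
enter $S$ more than once. An arborescence that enters $S$ exactly once has $|S|-1$
arcs inside $S$, and hence connects $S$. Pick $k$ arborescences independently and
uniformly. The probability that none connects $S$ is at most
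$(4\eta)^k\le2^{-k\sqrt{\log_2n}}$. For a large enough $k=O(\sqrt{\log n})$ we can
take a union bound over all nearly tight sets. Finally, delete $r$ from each chosen
arborescence, forget the directions, and complete the forest arbitrarily to a tree
on $V-r$.
\end{proof}

\section{Encoding linear programs in graphs}\label{sec:encode}

A \emph{triple system} has nonnegative variables $z_0,z_1,\dots$, the equation
$z_0=0$, and a list of equations $z_i+z_j+z_l=1$ called \emph{triples}. A variable
may occur more than once in a triple, and every variable must occur in some triple.
We first encode a linear system as a triple system, and then a triple system as a
graph.

\subsection{From linear systems to triples}\label{sec:triples}

Let $A,b,N,M,U,P$ be as in Theorem~\ref{thm:univ}. Let $\Gamma=2^L$ be the least
power of two that is at least $MU$. Since $M\le2^N$, we have $L=O(N+\log U)$.

\begin{lemma}\label{lem:triples}
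One can construct in $\tO(N+L)$ time a triple system with $O(N+L)$ triples and
distinguished variables $\xi=(\xi_1,\dots,\xi_d)$ with the following properties.
\begin{itemize}
\item[\textup{(i)}] A solution is determined by $\xi$, and every
$x\in P\cap[0,U]^d$ equals $\Gamma\xi$ for some solution.
\item[\textup{(ii)}] If a nonnegative vector satisfies every equation to within
$\theta\ge0$, then $\|A(\Gamma\xi)-b\|_\infty=O(\theta M\Gamma)$.
\end{itemize}
\end{lemma}

\begin{proof}
We express an \emph{addition} $z+z'=z''$ by the two triples $z+z'+w=1$ and
$z''+z_0+w=1$, where $w$ is a new variable. They are satisfiable exactly when
$z+z'=z''\le1$, and then $w$ is determined.

Include the triple $h_0+z_0+z_0=1$ and the additions $h_{j+1}+h_{j+1}=h_j$ for
$0\le j<L$. They force the variable $\xi_0:=h_L$ to equal $1/\Gamma$. Include also
$\xi_j+z_0=\xi_j$ for each $j$, so that $\xi_j$ occurs in a triple.

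Row $i$ of the system becomes $\sum_jA_{ij}\xi_j-b_i\xi_0=0$. Move the terms with
negative coefficients to the right. Compute each term $a\xi_j$ by doubling and
adding along the binary expansion of $a$, with a new variable for each intermediate
result. Sum the terms on each side by further additions; an empty sum is $z_0$.
Equate the two sides by an addition with summand $z_0$. Over all rows this takes
$O(N)$ additions.

All variables are determined by $\xi$. If $\Gamma\xi\in P\cap[0,U]^d$, then every
$\xi_j$ and every intermediate result is at most $MU/\Gamma\le1$, so all triples can
be satisfied. This proves (i).

For (ii), each addition holds to within $3\theta$. Halving also halves the previous
error, so $|\xi_0-1/\Gamma|=O(\theta)$. Consider a variable that computes a
nonnegative integer combination of $\xi_0,\dots,\xi_d$ with coefficient sum $a\ge1$.
By induction on the additions, it is within $3(a-1)\theta$ of that combination.
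Therefore $|\sum_jA_{ij}\xi_j-b_i/\Gamma|=O(M\theta)$ for each row $i$. Multiplying
by $\Gamma$ gives (ii).
\end{proof}

\subsection{From triples to graphs}

\begin{lemma}\label{lem:graph}
Given a triple system with $k$ triples, one can construct in $\tO(k)$ time a
connected simple graph $G$ of maximum degree $3$ on $n=\Theta(k)$ vertices, and an
edge $e(j)$ for each variable $z_j$, with the following properties.
\begin{itemize}
\item[\textup{(i)}] The map given by $z_j=y_{e(j)}$ is a bijection from $\SE(G)$ to
the solutions of the system.
\item[\textup{(ii)}] If $y\in Q(G)$ and $y(E)\le n+\nu$, then the values
$z_j=y_{e(j)}$ satisfy every equation to within $O(k\nu)$.
\end{itemize}
\end{lemma}

We prove the lemma in the remainder of this section. A \emph{link} $u\sim v$ is a
path of length two from $u$ to $v$ through a new vertex of degree two.

\paragraph{The ring.}
For each triple we create a \emph{block} with vertices
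$a,a',u_1,u_2,u_3,v_1,v_2,v_3$. It contains the three paths $a\,u_i\,v_i\,a'$, one
for each of the three occurrences of variables in the triple. It also contains the
links $v_1\sim u_2$ and $v_2\sim u_3$. Arrange the blocks in a cycle, and link $v_3$
of each block to $u_1$ of the next. Call this graph $G_0$. Each block has the
following three Hamiltonian paths from $u_1$ to $v_3$:
\begin{equation}\label{eq:paths}
\begin{aligned}
&u_1\,v_1\sim u_2\,a\,u_3\sim v_2\,a'\,v_3,\\
&u_1\,a\,u_3\sim v_2\,u_2\sim v_1\,a'\,v_3,\\
&u_1\,a\,u_2\sim v_1\,a'\,v_2\sim u_3\,v_3.
\end{aligned}
\end{equation}
The $i$th of these consists of both links, the edge $u_iv_i$, and the edges $au_j$
and $v_ja'$ for $j\ne i$.

\paragraph{Ladders.}
To \emph{insert a ladder} on two distinct edges $e=p_0p_5$ and $f=q_0q_5$, replace
them by paths $p_0p_1\cdots p_5$ and $q_0q_1\cdots q_5$ with new inner vertices, and
add the links $p_i\sim q_i$ for $i=1,\dots,4$. We call the two paths the
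\emph{rails}. This is the exclusive-or gadget of~\cite{GJT}.

We obtain $G$ from $G_0$ in two steps.
\begin{itemize}
\item For one occurrence of $z_0$, subdivide its edge $v_ia'$, which turns that edge
into a link.
\item List the occurrences of each variable in some order. For every two consecutive
occurrences, insert a ladder on the edge $u_iv_i$ of the earlier one and the edge
$au_j$ of the later one.
\end{itemize}
No edge of $G_0$ is modified twice. The graph $G$ is simple and connected, has
maximum degree $3$, and has between $11k$ and $47k+1$ vertices. Every edge of $G_0$
has become a path of length $1$, $2$ or $5$. We fix one end edge of that path and
call it the \emph{representative} of the original edge. The edge $e(j)$ is the
representative of the edge $u_iv_i$ of the first occurrence of $z_j$.

\paragraph{From $y$ to a solution of the system.}
Let $y\in Q(G)$ with $y(E)\le n+\nu$. Write $\approx$ for equality up to an additive
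$O(\nu)$. Each degree $y(\delta(v))$ is at least $2$, and the degrees sum to at most
$2n+2\nu$. So $y(\delta(v))\approx2$ for all $v$. Moreover, for every nonempty
$S\subsetneq V$,
\begin{equation}\label{eq:subtour}
y(E[S])=\tfrac12\Bigl(\sum_{v\in S}y(\delta(v))-y(\delta(S))\Bigr)\le|S|-1+\nu.
\end{equation}
Taking $|S|=2$ shows that $y_e\le1+\nu$ for all $e$. The middle vertex of a link has
$y$-degree at least $2$, so both edges of a link have $y_e\approx1$.

Consider a ladder. Each inner vertex of a rail meets one link, so its two rail edges
sum to $\approx1$. Thus the edges of one rail carry approximately $s,1-s,s,1-s,s$,
and those of the other carry approximately $t,1-t,t,1-t,t$, for some $s$ and $t$.
Apply \eqref{eq:subtour} to the six vertices of the first and second links, and then
to the six vertices of the second and third links. We get
\[
4+(1-s)+(1-t)\le5+O(\nu)\qquad\text{and}\qquad4+s+t\le5+O(\nu).
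\]
Hence $s+t\approx1$.

Define the \emph{value} of an edge of $G_0$ to be the $y$-value of its
representative. By the above, both end edges of its path carry approximately this
value. So the values at each vertex of $G_0$ sum to $\approx2$. In a block, let
$\zeta_i$ be the value of $u_iv_i$. The degrees of $u_i$ and $v_i$ show that $au_i$
and $v_ia'$ have value $\approx1-\zeta_i$. The degree of $a$ then gives
\[
\zeta_1+\zeta_2+\zeta_3\approx1.
\]
The subdivided edge has value $\approx1$, so its occurrence of $z_0$ has
$\zeta\approx0$. The ladder between consecutive occurrences with values $\zeta$ and
$\zeta'$ gives $\zeta+(1-\zeta')\approx1$, that is, $\zeta\approx\zeta'$. A variable
has at most $3k$ occurrences, so each occurrence of $z_j$ has a value within
$O(k\nu)$ of $y_{e(j)}$. This proves (ii).

If $y\in\SE(G)$ we can take $\nu=0$, and all these relations are exact. Then
$(y_{e(j)})_j$ solves the triple system. The relations also determine every
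coordinate of $y$ from these values, so the map in (i) is injective.

\paragraph{From a solution of the system to $y$.}
Let $z$ be a solution. In each block choose the $i$th path of \eqref{eq:paths} with
probability equal to the value of the $i$th variable of the triple. Together with
the links between blocks, this gives a random Hamiltonian cycle of $G_0$. Its
expected incidence vector $y$ lies in $\SE(G_0)$. At an occurrence of $z_j$, it
gives $z_j$ to the edge $u_iv_i$, and $1-z_j$ to the edges $au_i$ and $v_ia'$. So
the edge to be subdivided has value $1$, and the two edges of each ladder have
values that sum to $1$.

We perform the modifications one at a time, keeping $y$ in the subtour polytope of
the current graph. Consider a ladder on $e$ and $f$, with $y_e=s$ and $y_f=1-s$, and
let $W$ be its set of twelve new vertices. Each of the paths
\begin{align*}
P_e&=p_0\,p_1\sim q_1\,q_2\sim p_2\,p_3\sim q_3\,q_4\sim p_4\,p_5,\\
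P_f&=q_0\,q_1\sim p_1\,p_2\sim q_2\,q_3\sim p_3\,p_4\sim q_4\,q_5
\end{align*}
visits all of $W$. Define $y'$ by removing $e$ and $f$, and adding weight $s$ along
$P_e$ and weight $1-s$ along $P_f$. All degrees equal $2$.

Now consider a cut. Suppose both sides contain old vertices. The path $P_e$ crosses
the cut whenever the ends of $e$ are separated, and likewise for $P_f$. So the
$y'$-weight of the cut is at least the $y$-weight of the induced cut of the old
graph, which is at least $2$. Otherwise, one side is a nonempty subset of $W$. Both
paths enter and leave this side, so the cut has weight at least $2s+2(1-s)=2$.

The subdivision is handled by the same argument, with a single path of weight $1$.
Each representative receives the value of the edge it represents. So we end with a
point $y\in\SE(G)$ that has $y_{e(j)}=z_j$ for all $j$. This proves (i), and
completes the proof of Lemma~\ref{lem:graph}.

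\section{Assembling the pieces: Proofs of the main theorems}\label{sec:final}

\paragraph{Universality (Theorem~\ref{thm:univ}).}
Apply Lemma~\ref{lem:graph} to the system of Lemma~\ref{lem:triples}, and let $e_j$
be the edge of the variable $\xi_j$. If $y\in Q(G)$ and $y(E)\le(1+\eps)n$, the
triple system holds to within $\theta=O(k\eps n)=O(\eps n^2)$. Since $\Gamma<2MU$,
Lemma~\ref{lem:triples}(ii) gives part (ii). The case $\eps=0$ shows that
$\pi(\SE(G))\subseteq P$. Injectivity and the other inclusion follow from part (i)
of the two lemmas. \qed

\paragraph{Equivalence (Theorem~\ref{thm:main}).}
For (a), minimize $\ip{c}{y}$ subject to $\mathcal F$, and add the circulation
equations if $G$ is directed. Lemma~\ref{lem:sample} gives the size. The program is
a relaxation with a nonnegative objective, so it has an optimum, of value at most
$\HK(G,c)$. By Lemma~\ref{lem:value}, equality holds with high probability.

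Optimal vectors $y_1,\dots,y_h$ of independent copies satisfy the hypothesis of
Lemma~\ref{lem:avg} with $\rho=n^{-\gamma}$. So their average lies in $Q(G)$ with
high probability. It costs at most $\HK(G,c)$, and it is a circulation in the
directed case. It is therefore optimal.

For (b), apply Theorem~\ref{thm:univ} with $U=2^N$. A determinant is bounded in
absolute value by the product of the $\ell_1$-norms of its rows. So every
subdeterminant of $[A\mid b]$ is at most $\prod_a(1+|a|)\le2^N$ in absolute value.
By Cramer's rule, a nonempty $P$ has a vertex in $[0,U]^d$. Hence $P\ne\emptyset$ if
and only if $\SE(G)\ne\emptyset$. Every $y\in Q(G)$ has
$y(E)=\frac12\sum_vy(\delta(v))\ge n$, with equality exactly when $y\in\SE(G)$. So
$\HK(G,\ones)=n$ if and only if $P\ne\emptyset$, and then $\pi$ maps every optimal
solution into $P$. \qed

\begin{remark}
The proof of (b) needs only $\Gamma\ge MU$, so we may take $\Gamma=4^N$. The
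construction then uses a constant number of counters and runs in logarithmic space.
Linear programming is P-complete~\cite{DLR}. Hence deciding whether
$\HK(G,\ones)=n$ is P-complete for graphs of maximum degree $3$. The parallel
approximation scheme of~\cite{KWY} thus has no exact counterpart in NC unless
$\mathrm{NC}=\mathrm{P}$.
\end{remark}

\paragraph{Running times (Theorem~\ref{thm:algo}).}
It suffices to treat directed instances. Indeed, replace each undirected edge by two
opposite arcs of the same cost. Splitting $y_e$ equally between the two arcs, or
adding their values, converts feasible solutions in either direction at equal cost.
Write $\HK=\HK(G,c)$. The next lemma is a routine application of the solvers
of~\cite{CLS,LS} and is proved in the appendix.

\begin{lemma}\label{lem:solve}
In $\tO(m)$ time one can delete arcs from $G$, preserving strong connectivity and
$\HK$, and find a circulation $y^\circ\in Q(G)$ of cost at most $2n\HK$, so that the
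following holds. Given a relaxation of size $p\le n^{O(1)}$ with at most $d$
constraints, where $d\ge n$, one can compute with high probability a circulation
$y\ge0$ of cost at most $(1+\eps)\HK$ that gives weight at least $2$ to every
enforced cut. This can be done in $O(p^{2.3719}\log(n/\eps))$ time, and also in
$(p+d^2)\sqrt d\,\polylog(n/\eps)$ time.
\end{lemma}

For (a), apply Lemma~\ref{lem:solve} to $h=O(\log n)$ independent copies of
$\mathcal F$, each of size $p=O(m\log^3n)$, and return the average. It is a
circulation of cost at most $(1+\eps)\HK$. By Lemmas~\ref{lem:sample}
and~\ref{lem:avg}, it lies in $Q(G)$ with high probability. The total time is
$O(m^{2.372}\log(n/\eps))$.

For (b), we may assume $\log(1/\eps)\le n$, since otherwise the ellipsoid method
meets the bound. Start with $x_0=y^\circ$, and do the following in round
$t=0,1,\dots$
\begin{itemize}
\item Sample $k=O(\sqrt{\log n})$ trees for $x_t$ by Lemma~\ref{lem:cover}.
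\item Build the relaxation of Lemma~\ref{lem:many}. Apply Lemma~\ref{lem:solve} to
it, with accuracy $\eps/2$, to obtain $y_t$.
\item Set $x_{t+1}=(x_t+\eta y_t)/(1+\eta)$.
\end{itemize}
Every $x_t$ is a circulation. We show by induction that $x_t\in Q(G)$. If
$x_t(\delta(S))>2(1+\eta)$, then $x_{t+1}(\delta(S))>2$ because $y_t\ge0$. Otherwise
the cut is enforced, so both $x_t$ and $y_t$ give it weight at least $2$, and so
does $x_{t+1}$. For the cost, we have
\[
\ip{c}{x_t}\le(1+\eps/2)\HK+(1+\eta)^{-t}\cdot2n\HK.
\]
This is at most $(1+\eps)\HK$ after $O(\eta^{-1}\log(n/\eps))$ rounds, and
$\eta^{-1}=n^{o(1)}$. The number of rounds is polynomial in $n$, so all of them
succeed with high probability. In each round $d=\tO(n)$ and
$p=\tO(k2^km)\le n^{2+o(1)}$. A round therefore takes
$n^{2.5+o(1)}\polylog(1/\eps)$ time, and so does the whole algorithm. \qed

\appendix
\section{Solving a relaxation numerically}

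Here we prove Lemma~\ref{lem:solve}. We use two solvers for programs
$\min\{\ip{c}{z}:Bz=g,\ z\ge0\}$ in which $B$ has full row rank.

\begin{itemize}
\item \emph{Cohen, Lee and Song}~\cite[Theorem 2.1]{CLS}. Suppose there are $p$
variables and every feasible point has $\ell_1$-norm at most $W$. For
$0<\theta\le1$, the algorithm returns $z\ge0$ whose cost is at most the optimum plus
$\theta\|c\|_\infty W$, and which satisfies
$\|Bz-g\|_1\le\theta(W\sum_{i,j}|B_{ij}|+\|g\|_1)$. Its expected time is
$p^{\max\{\omega,\,5/2-\alpha/2,\,13/6\}+o(1)}\log(p/\theta)$. Here $\omega<2.3716$
and $\alpha>0.32$ are the exponent and the dual exponent of matrix
multiplication~\cite{VXXZ}. With $O(\log n)$ restarts, the time bound holds with
high probability.

\item \emph{Lee and Sidford}~\cite{LS}. Suppose $B$ has $d$ rows and at most $p$
columns and nonzeros, we also require $z\le W\ones$, and we are given a feasible
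point at distance at least $1$ from all the bounds. With high probability the
algorithm returns a feasible point whose cost is within $\theta$ of the optimum. Its
time is $(p+d^2)\sqrt d\,\polylog(pW(1+\|c\|_\infty)/\theta)$.
\end{itemize}

\paragraph{Preprocessing.}
Compute shortest path trees into and out of a vertex $r$. Scale the costs so that
\[
\max_v\operatorname{dist}(r,v)+\max_v\operatorname{dist}(v,r)=1.
\]
A feasible solution supports a unit flow between any ordered pair of vertices, so
$\HK\ge1/2$. The weight on an arc of cost more than $1$ can be rerouted through $r$
at lower cost without losing feasibility, so we delete all such arcs. Let $y^\circ$
be the sum, over all $v$, of the closed walks from $r$ to $v$ and back along the two
trees. It can be computed from subtree sizes. It is a circulation in $Q(G)$ of cost
at most $n\le2n\HK$. In particular $\HK\le n$.

\paragraph{Optimal solutions are bounded.}
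Let $y^*$ be optimal, and call an arc \emph{heavy} if its value exceeds $1$. There
is no directed cycle of heavy arcs. Otherwise we could decrease $y^*$ slightly along
it, and every directed cut containing one of its arcs would keep weight at least
$1$. Given a heavy arc $(u,v)$, let $S$ be the set reachable from $v$ along heavy
arcs. Then $u\notin S$, and no heavy arc leaves $S$. Since $y^*$ is a circulation,
$y^*_{uv}$ is at most the weight leaving $S$, which is at most $m$. Thus
$y^*(E)\le m^2$.

\paragraph{Calling a solver.}
Add the circulation equations and slack variables to the relaxation, to get a system
$Bz=g$, $z\ge0$. The vector $y^*$ extends to a solution $z^*$ with
$\|z^*\|_1\le n^{O(1)}$. Let $\beta=\eps/(2n+4)$ and $\Lambda=2(n+1)/\beta$, and
consider
\[
\min\ \ip{c}{y}+\Lambda\ip{\ones}{z^++z^-}\quad\text{subject to}\quad
Bz+z^+-z^-=g,\quad z,z^+,z^-\ge0.
\]
This program has full row rank. Let $W=n^{O(1)}$ be large enough. For the first
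solver, add a new slack variable and an equation stating that all variables sum to
$W$. For the second, bound each variable by $W$, and start from $z=\ones$ and
$z^\pm=\ones+\max\{\pm(g-B\ones),0\}$. In both cases $z^*$ shows that the optimum is
at most $\HK$.

Choose $\theta=(\eps/n)^{O(1)}$ so that the error in the objective and the
$\ell_1$-error in the equations are both at most $\beta/2$. This gives the two
running times in the lemma. The output has $\ip{c}{y}\le\HK+\beta$ and
$\|z^++z^-\|_1\le(n+1)/\Lambda=\beta/2$. Hence $\|Bz-g\|_1\le\beta$.

\paragraph{Repairing the output.}
Every enforced cut now has weight at least $2-2\beta$, and the absolute imbalances
of $y$ at the vertices sum to at most $\beta$. Cancel the imbalance at each
$v\ne r$ by adding flow along a shortest path to or from $r$. This costs at most
$\beta$ and makes $y$ a circulation. Then add $\beta y^\circ$, which costs at most
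$\beta n$ and adds at least $2\beta$ to every cut. The final cost is at most
$\HK+(n+2)\beta=\HK+\eps/2\le(1+\eps)\HK$. \qed

\end{document}
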